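# An asymptotic formula for commuting pairs of integer matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Browning, Sawin and Wang suggested that the number of commuting pairs of $n\times n$ integer matrices with entries in $[-T,T]$ has order $T^{n^2+1}$. We prove this for every $n\ge3$, in the stronger form of an asymptotic formula with an explicit constant. For $n\ge5$ the error term is best possible.

## 1. Introduction

Write $\|A\|=\max|a_{ij}|$ and

$$N_n(T)=\#\{(A,B)\in M_n(\mathbb Z)^2:\ \|A\|,\|B\|\le T,\ AB=BA\}.$$

### Previous results

The commuting variety has dimension $n^2+n$, which gives $N_n(T)\ll T^{n^2+n}$. Browning, Sawin and Wang [BSW] proved

$$T^{n^2+1}\ll N_n(T)\ll T^{n^2+2-\frac{2}{n+1}}$$

and suggested that the lower bound is the true order. Chapman and Mudgal [CM] confirmed this for $n=3$, and showed that $N_2(T)\sim\frac{10\zeta(2)}{3\zeta(3)}(2T)^5$.

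These are the strongest results I know. They are quoted from memory, without a literature search. They leave the order of magnitude open for every $n\ge4$, and the asymptotic formula open for every $n\ge3$.

### New results

Put $\delta_3=1/4$, $\delta_4=3/7$, and $\delta_n=1$ for $n\ge5$.

**Theorem 1.** *For every $n\ge3$ and real $T\ge1$,*

$$N_n(T)=\frac{2(n+3)}{n+1}\,\frac{\zeta(n^2-2)}{\zeta(n^2-1)}\,(2T)^{n^2+1}+O_n\big(T^{n^2+1-\delta_n}\big).$$

The function $N_n(T)$ is constant between consecutive integers, so the error cannot be $o(T^{n^2})$. The error term is therefore optimal for $n\ge5$. I do not claim optimality for $n=3,4$. At $n=2$ the leading constant agrees with that of [CM].

Call $(A,B)$ *trivial* if $I,A,B$ are linearly dependent. Trivial pairs commute, and they supply the main term. The substance of the paper is the following bound.

**Theorem 2.** *For $n\ge3$, the number of nontrivial pairs counted by $N_n(T)$ is $O_n(T^{n^2+1-\delta_n})$.*

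### Method and credit

Anderson and O'Dorney [AO, §4] count matrices with reducible characteristic polynomial by working modulo a prime $p>T$ and decomposing their weight into indicator functions of affine subspaces. The Fourier transform of each piece is supported on an annihilator. A Fourier coefficient is then bounded by *counting the subspaces whose annihilator contains the frequency*, and frequencies are sorted by how degenerate they are.

We make a similar count with cosets of centralizers. From [BSW], who also work modulo a large prime, we take the use of the Fouvry–Katz stratification. Their uniform estimate saves a factor $p^{n-1}$ in each nonzero Fourier coefficient. The subspace count saves $p^{2n-3}$ outside an explicit exceptional set. We also remove the trivial pairs before taking the Fourier transform, which lets us get below $T^{n^2+1}$.

## 2. Notation and tools

Fix $n\ge3$ and put

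$$m=n^2-1,\qquad r=n-1,\qquad \mathfrak g=\mathfrak{sl}_n.$$

Implied constants depend only on $n$. The prime $p$ is large in terms of $n$, and $\psi(t)=e^{2\pi it/p}$. The letter $K$ denotes an algebraically closed field of characteristic $0$ or greater than $n$. The pairing $\langle A,B\rangle=\operatorname{tr}(AB)$ is nondegenerate on both $M_n(K)$ and $\mathfrak g(K)$.

**Box bound.** Let $E\subset K^D$ be constructible of dimension at most $d$, defined by boundedly many equations and inequations of bounded degree. Then

$$|E\cap\Omega^D|\ll|\Omega|^d$$

for every finite nonempty $\Omega\subset K$. This standard bound follows by slicing the closure of $E$ with coordinate hyperplanes, using Bézout's theorem and induction. Every set to which we apply it is a fibre of a constructible family over $\mathbb Z$ depending only on $n$, so the constants are uniform.

**Stratification theorem** (Fouvry–Katz [FK, Theorem 1.1]). *Let $X\subset\mathbb A^D_{\mathbb Z}$ be locally closed with $\dim X_{\mathbb C}\le d$. There are closed subschemes $\mathbb A^D_{\mathbb Z}=E_0\supset E_1\supset\dots\supset E_D$, with $E_j$ of relative dimension at most $D-j$, such that*

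$$\sum_{x\in X(\mathbb F_p)}\psi(x\cdot\xi)\ll_X p^{(d+j-1)/2}\qquad(\xi\in\mathbb F_p^D\setminus E_j(\mathbb F_p),\ 1\le j\le D).$$

This is the only deep result we use. On $\mathfrak g$ or $\mathfrak g^2$ we may replace the dot product by the trace pairing, since they differ by a fixed linear map that is invertible modulo $p$.

**Lemma 3.** *Let $\mathbb A^D$ be $\mathfrak g$ or $\mathfrak g^2$. Fix finitely many locally closed subschemes $X_i$ with $\dim (X_i)_{\mathbb C}\le d_i$, and let*

$$F(\xi)=\sum_i\alpha_i\sum_{x\in X_i(\mathbb F_p)}\psi(\langle x,\xi\rangle),\qquad |\alpha_i|\,p^{d_i/2}\le p^\kappa.$$

*Let $1\le k\le D$ be an integer and let $1\le R\le p^{1/2}$. If $\mathcal F$ is a set of integer points of norm at most $R$ on which $F\ll p^{\kappa+k/2}$, then*

$$\sum_{\xi\in\mathcal F}|F(\xi)|\ll p^{\kappa+k/2}R^{D-k}.$$

*Proof.* Let $E_j$ be the union of the $j$-th Fouvry–Katz subschemes of the $X_i$. By the box bound, $O(R^{D-j})$ points of $\mathcal F$ reduce into $E_j$. For $j<k$ we have $F\ll p^{\kappa+j/2}$ on $E_j\setminus E_{j+1}$. On $E_k$ we use the hypothesis. The sum is thus $\ll\sum_{j=0}^k p^{\kappa+j/2}R^{D-j}$, and the last term is the largest. ∎

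## 3. Bounding Fourier coefficients by counting subspaces

For $U,V\in\mathfrak g(\mathbb F_p)$ put

$$S(U,V)=\sum_{\substack{A,B\in\mathfrak g(\mathbb F_p)\\ AB=BA}}\psi(\langle A,U\rangle+\langle B,V\rangle).$$

For a linear subspace $P\subset\mathfrak g(K)$ define

$$Y(P)=\{Z\in M_n(K):\operatorname{tr}(Z^iW)=0\text{ for all }W\in P,\ i\ge0\},$$

$$\sigma(P)=n^2-\dim Y(P).$$

By Cayley–Hamilton, only the equations with $1\le i\le n-1$ are needed.

**Proposition 4.** *If $P$ is the span of $U,V$ over $K=\overline{\mathbb F}_p$, then $S(U,V)\ll p^{m+r-\sigma(P)}$.*

*Proof.* Detect the condition $[A,B]=0$ by $p^{-m}\sum_Z\psi(\langle Z,[A,B]\rangle)$. Since $\langle Z,[A,B]\rangle=\langle[Z,A],B\rangle$, summing over $B$ gives

$$S(U,V)=\sum_{Z\in\mathfrak g(\mathbb F_p)}\ \sum_{A:\,[A,Z]=V}\psi(\langle A,U\rangle).$$

Let $C(Z)$ be the centralizer of $Z$ in $\mathfrak g(\mathbb F_p)$. The inner sum is empty unless $V\perp C(Z)$. When nonempty it runs over a coset of $C(Z)$, so it vanishes unless $U\perp C(Z)$. Hence

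$$|S(U,V)|\le\sum_{Z:\ U,V\perp C(Z)}|C(Z)|.\tag{1}$$

We sort $Z$ by *Jordan type* $\tau$, meaning the list of Jordan block sizes grouped by eigenvalue. There are finitely many types. Let $e_\tau$ be the number of distinct eigenvalues, and let $J_\tau(\lambda)$ be the Jordan matrix with distinct eigenvalues $\lambda_1,\dots,\lambda_{e_\tau}$. Its centralizer $\mathfrak c_\tau\subset M_n(K)$ does not depend on $\lambda$. Write $c_\tau=\dim\mathfrak c_\tau$.

Let $\mathcal Z_\tau\subset Y(P)$ be the set of matrices of type $\tau$ whose centralizer is orthogonal to $P$, and let

$$G_\tau=\{g\in GL_n(K):g\mathfrak c_\tau g^{-1}\perp P\}.$$

The map $(g,\lambda)\mapsto gJ_\tau(\lambda)g^{-1}$, with $g\in G_\tau$, is onto $\mathcal Z_\tau$ and has fibres of dimension $c_\tau$. So, when these sets are nonempty,

$$\dim\mathcal Z_\tau+c_\tau=\dim G_\tau+e_\tau.$$

Now use a classical device from the study of the commuting variety: form a type $\tau'$ by giving each block of $\tau$ its own eigenvalue. Then $c_{\tau'}=n$, $e_{\tau'}\ge e_\tau$ and $\mathfrak c_{\tau'}\subset\mathfrak c_\tau$. In particular $G_\tau\subset G_{\tau'}$, and so

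$$\dim\mathcal Z_\tau+c_\tau\le\dim\mathcal Z_{\tau'}+n\le n^2+n-\sigma(P).\tag{2}$$

Both $\mathcal Z_\tau$ and the centralizers are stable under adding scalars. Passing to trace zero therefore lowers each dimension on the left by one. By the box bound, type $\tau$ contributes $O(p^{n^2+n-2-\sigma(P)})$ to (1). Finally, $n^2+n-2=m+r$. ∎

Taking $P=0$ and $K=\mathbb C$ in (2) also recovers the fact that the commuting variety in $\mathfrak g^2$ has dimension at most $m+r$.

## 4. Lower bounds for $\sigma$

The function $\sigma$ is invariant under conjugation. The projectivizations of the cones $Y(P)$ form a closed family over the Grassmannian. Upper semicontinuity of fibre dimension gives

$$\sigma(P)\ge\sigma(P_0)\quad\text{whenever $P_0$ is a limit of conjugates of }P.\tag{3}$$

We will degenerate most planes (two-dimensional subspaces) to one of two models. First we identify the exceptions.

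Call a plane $P=\operatorname{span}(U,V)\subset\mathfrak g(K)$ *special* if $x\wedge Ux\wedge Vx=0$ for all $x\in K^n$, or if the same holds for $U^{\mathsf T},V^{\mathsf T}$.

**Lemma 5.** *If $P$ is special then, after possibly transposing,*

$$U=\lambda I+wu,\qquad V=\mu I+wv$$

*for a column $w$ and rows $u,v$. In particular, every element of $P$ has minimal polynomial of degree at most $2$.*

*Proof.* Suppose $x\wedge Ux\wedge Vx$ vanishes identically. The vectors of quadratic forms $x\wedge Ux$ and $x\wedge Vx$ are nonzero and proportional over $K(x)$. Thus

$$f\cdot(x\wedge Ux)=g\cdot(x\wedge Vx)$$

for coprime nonzero forms $f,g$ of equal degree. If they were constant, the traceless matrix $fU-gV$ would be scalar, hence zero. So their degree is positive.

Now $g$ divides every entry of $x\wedge Ux$, so the hypersurface $g=0$ lies in the union of the eigenspaces of $U$. One eigenspace is therefore a hyperplane, and $U=\lambda I+wu$. Similarly $V=\mu I+w'v$. The identity becomes $(ux)(vx)\,x\wedge w\wedge w'=0$. Since $n\ge3$, the columns $w$ and $w'$ are proportional. ∎

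For a nonzero column $u$ and a nonzero row $v$, both of length $n-2$, define the model plane

$$P_{u,v}=\operatorname{span}\left(E_{1n},\ \begin{pmatrix}0&v&0\\0&0&u\\0&0&0\end{pmatrix}\right).$$

Here $E_{1n}$ is the matrix unit and the blocks have sizes $1,n-2,1$.

**Lemma 6.** *We have $\sigma(P_{u,v})\ge2n-3$ if $vu\ne0$, and $\sigma(P_{u,v})\ge2n-4$ if $vu=0$.*

*Proof.* Put $x=e_1$ and $y=e_n^{\mathsf T}$. Let $\mathcal I$ be the variety of triples $(Z,x',y')$, consisting of a matrix, a column and a row, such that

$$yZ^ix=0,\qquad y'Z^ix+yZ^ix'=0\qquad(i\ge0).\tag{4}$$

We first show that $\dim\mathcal I\le n^2+1$.

For $Z$ satisfying the first set of equations, put

$$L_1=\operatorname{span}\{Z^ix:i\ge0\},\qquad L_2=\bigcap_{i\ge0}\ker(yZ^i).$$

These spaces are $Z$-invariant, and $x\in L_1\subset L_2\subset\ker y$. Let $f$ and $g$ be the characteristic polynomials of $Z$ on $L_1$ and on $K^n/L_2$. Stratify by

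$$a=\deg f,\qquad b=\deg g,\qquad d=\deg\gcd(f,g),$$

and put $c=n-a-b$. We count dimensions in three steps.

*The flag.* The flags $L_1\subset L_2$ correspond to flags in $\ker y/Kx$ with steps $a-1,c,b-1$. They form a variety of dimension

$$(a-1)(b-1)+c(a+b-2).$$

*The matrix.* The matrices preserving a given flag form a space of dimension $n^2-ab-c(a+b)$. Here $f,g$ are the characteristic polynomials of two independent diagonal blocks. Pairs of monic polynomials with a common factor of degree $d$ have codimension at least $d$. Each fibre of the characteristic polynomial map on $M_a$ is a finite union of conjugacy classes, so has dimension at most $a^2-a$, and likewise for $M_b$. Hence $Z$ ranges over a set of dimension at most

$$n^2-ab-c(a+b)-d.$$

*The vectors.* The vector $x$ is cyclic for $L_1$. So as $y'$ varies, the series $\sum_i(y'Z^ix)t^{-i-1}$ ranges over all fractions $F(t)/f(t)$ with $\deg F<a$. Likewise $\sum_i(yZ^ix')t^{-i-1}$ ranges over all $G(t)/g(t)$ with $\deg G<b$. These two spaces intersect in dimension $d$. The second set of equations in (4) therefore has rank $a+b-d$, and its solution space has dimension

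$$2n-a-b+d.$$

The three displayed quantities sum to $n^2+1$, as claimed.

Conjugation by $\operatorname{diag}(z,h,1)$, with $z\in K^\times$ and $h\in GL_{n-2}(K)$, sends $(u,v)$ to $(hu,zvh^{-1})$. The pairs with $vu\ne0$ form one orbit, of dimension $2n-4$. For $n\ge4$, the pairs of nonzero vectors with $vu=0$ form one orbit, of dimension $2n-5$. Let $\mathcal O$ be either orbit.

For $(u,v)\in\mathcal O$ and $\alpha,\beta\in K$, let $x'$ be the column $(\alpha,u,0)$ and $y'$ the row $(0,v,\beta)$. Then $xy$ and $xy'+x'y$ span $P_{u,v}$, so (4) says exactly that $Z\in Y(P_{u,v})$. Consequently

$$\dim Y(P_{u,v})+\dim\mathcal O+2\le n^2+1.$$

Thus $\sigma(P_{u,v})\ge\dim\mathcal O+1$. ∎

**Proposition 7.** *Let $P\subset\mathfrak g(K)$ be a nonzero subspace.*

*(a) We always have $\sigma(P)\ge n-1$.*

*(b) If $P$ is a nonspecial plane, then $\sigma(P)\ge\max(2n-4,3)$.*

*(c) If $P$ is a plane containing a matrix whose minimal polynomial has degree at least $3$, then $\sigma(P)\ge2n-3$.*

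*(d) For $n=3$, the independent pairs $(U,V)$ whose span has $\sigma\le3$ form a set of dimension at most $11$.*

*Proof.* Let $D_t=\operatorname{diag}(t^{-1},1,\dots,1,t)$.

**(a)** Take $0\ne W\in P$. It is not scalar, so $W_{1n}\ne0$ in some basis. Then $t^2D_tWD_t^{-1}\to W_{1n}E_{1n}$ as $t\to0$. All traceless matrices of rank one are conjugate. By (3), it suffices to treat $P=KW_0$, where every row of $W_0$ equals $(1,\dots,1,1-n)$.

Suppose $\operatorname{diag}(z_1,\dots,z_n)\in Y(P)$. Then $\sum_j(W_0)_{jj}f(z_j)=0$ for every polynomial $f$. No nonempty proper subset of the diagonal entries of $W_0$ sums to zero, so all the $z_j$ are equal. The cone $Y(P)$ thus meets the $n$-dimensional space of diagonal matrices in a line. Every component of $Y(P)$ contains $0$, so the affine dimension theorem gives $n-\sigma(P)\le1$.

**(b), (c)** Suppose we have a basis $U,V$ of $P$, a column $x$ and a row $y$ with

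$$yx=yVx=0,\qquad yUx\ne0,\qquad Vx\notin Kx,\qquad yV\notin Ky.\tag{5}$$

Choose coordinates with $x=e_n$ and $y=e_1^{\mathsf T}$. Then $U_{1n}\ne0$ and $V_{1n}=0$. The vectors $u=(V_{jn})_{1<j<n}$ and $v=(V_{1j})_{1<j<n}$ are nonzero, and $vu=yV^2x$. As $t\to0$, the matrices $t^2D_tUD_t^{-1}$ and $tD_tVD_t^{-1}$ tend to a basis of $P_{u,v}$. Hence $\sigma(P)\ge\sigma(P_{u,v})$.

For (b), take any basis $U,V$. On the irreducible quadric $\{(x,y):yx=0\}$, each of the following conditions is open and nonempty:

- $x,Ux,Vx$ are independent;
- $y,yU,yV$ are independent;
- $yUx\ne0$.

Choose a point satisfying all three, and subtract a multiple of $U$ from $V$ to make $yVx=0$. Then (5) holds and Lemma 6 applies. When $n=3$, the vectors $u,v$ are nonzero scalars, so $vu\ne0$ and $\sigma(P)\ge3$.

For (c), choose the basis so that the minimal polynomial of $V$ has degree at least $3$. By Lemma 5, $P$ is not special. So for generic $x$, neither $Ux$ nor $V^2x$ lies in $\operatorname{span}(x,Vx)$. Choose $y$ vanishing on $x$ and $Vx$, but on neither $Ux$ nor $V^2x$. Then (5) holds with $vu\ne0$, and Lemma 6 applies.

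**(d)** Take orthogonal complements in $M_3(K)$. For $0\ne W\in\mathfrak g(K)$, consider the quadratic form $q_W(Z)=\operatorname{tr}(WZ^2)$. Its radical is $\{Z:WZ+ZW=0\}$.

If $W$ is invertible, then all sums $\lambda_i+\lambda_j$ of its eigenvalues are nonzero, because $\operatorname{tr}W=0$. So $q_W$ has rank $9$, and its restriction to $W^\perp$ has rank at least $7$.

If $W$ has rank $2$, it is similar to $\operatorname{diag}(\lambda,-\lambda,0)$ or to a nilpotent Jordan block. It is then similar to $-W$ and has a $3$-dimensional centralizer. So $q_W$ has rank $6$, and its restriction to $W^\perp$ has rank at least $4$.

Now $Y(P)$ is the common zero set of $q_U,q_V$ in the $7$-dimensional space $P^\perp$. If $\sigma(P)\le3$, this zero set contains a hypersurface of $P^\perp$. There are two cases.

*The restrictions of $q_U,q_V$ to $P^\perp$ are dependent.* Then for some $0\ne W\in P$, the form $q_W$ vanishes on the hyperplane $P^\perp$ of $W^\perp$. By (a), $q_W$ is nonzero on $W^\perp$. So each $[W]\in\mathbb P^7$ allows at most two planes $P$. These planes form a family of dimension at most $7$, and their bases form a set of dimension at most $11$.

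*The restrictions have a common linear factor.* Then both forms vanish on a $6$-dimensional space $L\subset P^\perp$. It has codimension $2$ in $U^\perp$, so $q_U$ has rank at most $4$ on $U^\perp$. Hence $U$ is singular, and likewise so is $V$.

If $U$ has rank $2$, then $q_U$ has rank exactly $4$ on $U^\perp$. The space $L$ must then belong to one of its two one-parameter rulings. Since $V\in L^\perp$ and $\dim L^\perp=3$, these pairs form a set of dimension at most $7+1+3=11$. The same holds if $V$ has rank $2$. The pairs with both matrices of rank $1$ form a set of dimension $8$. ∎

## 5. Summing over frequencies

Let $S^*(U,V)$ be the sum $S(U,V)$ restricted to linearly independent pairs $(A,B)$. Put

$$\theta=\tfrac3{11}\quad(n=3),\qquad\theta=\tfrac29\quad(n=4),\qquad\theta=\tfrac1n\quad(n\ge5).$$

In every case $\theta\le1/n$.

**Proposition 8.** *If $1\le H\le p^\theta$, then*

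$$\sum_{\substack{U,V\in\mathfrak g(\mathbb Z)\\ \|U\|,\|V\|\le H}}|S^*(U,V)|\ll p^{m+r}.$$

*Proof.* The dependent pairs $(A,B)$ form the union of the $p+1$ spaces $\{(aX,bX):X\in\mathfrak g(\mathbb F_p)\}$, indexed by $[a:b]\in\mathbb P^1(\mathbb F_p)$. Any two of these meet only at zero. Therefore

$$S^*(U,V)=S(U,V)+p-p^m\,\#\{[a:b]:aU+bV\equiv0\bmod p\}.\tag{6}$$

Since $H\le p^{1/3}$, a fixed integral bilinear form in $U,V$ vanishes modulo $p$ only if it vanishes over $\mathbb Z$. Linear dependence is defined by such forms, and so is each of the two identities defining special planes. For our frequencies, these properties are thus the same modulo $p$ as in characteristic zero.

The zero frequency contributes $O(p^{m+r})$ by Proposition 4. We split the others into four classes.

**Class 1: nonzero dependent frequencies.** Write $(U,V)=(aW,bW)$ with $\gcd(a,b)=1$ and $W\in\mathfrak g(\mathbb Z)$. Then $0<\|W\|\le H/h$, where $h=\max(|a|,|b|)$.

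The set of independent commuting pairs is invariant under $GL_2(\mathbb F_p)$, so

$$S^*(U,V)=S^*(W,0)=\sum_{A\ne0}(|C(A)|-p)\,\psi(\langle A,W\rangle).$$

By (6) and Propositions 4 and 7(a), this is $O(p^m)$.

Split the last sum over the locally closed subschemes $X_c\subset\mathfrak g$ on which $\operatorname{ad}A$ has rank $m-c$. The weight on $X_c$ is $p^c-p$. The dimension bound for the commuting variety gives $\dim(X_c)_{\mathbb C}\le m+r-c$. The centralizer in $M_n$ of a nonscalar matrix has dimension at most $(n-1)^2+1$, so only $c\le m-2r$ occurs. Thus

$$p^c\,p^{(m+r-c)/2}\le p^{m-r/2}.$$

Lemma 3, with $D=m$, $\kappa=m-r/2$ and $k=r$, gives

$$\sum_{0<\|W\|\le H/h}|S^*(W,0)|\ll p^m(H/h)^{m-r}.$$

There are $O(h)$ pairs $(a,b)$ for each $h$, and $m-r=nr\ge6$. So this class contributes $O(p^mH^{nr})=O(p^{m+r})$.

For independent frequencies, (6) gives $S^*=S+p$. The added terms $p$ contribute $O(pH^{2m})=O(p^{m+1})$ in total, so it remains to sum $|S|$. Let $P$ be the span of $U,V$ over $\overline{\mathbb F}_p$, and put

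$$(s,\Delta)=(4,\,11)\quad(n=3),\qquad(s,\Delta)=(2n-3,\ n^2+2)\quad(n\ge4).$$

By Proposition 7(b), every nonspecial plane has $\sigma(P)\ge s-1$.

**Class 2: $P$ is special.** Apply Lemma 5 over $\overline{\mathbb Q}$. The eigenvalues $\lambda,\mu$ have multiplicity at least $n-1>n/2$. They are therefore rational, and so are integers of size $O(H)$.

After possibly transposing $U$ and $V$, the $n\times2n$ integer matrix $(U-\lambda I\mid V-\mu I)$ has rank one and entries $O(H)$. It determines the traceless matrices $U,V$. Writing it as a primitive column $w$ times an integer row, we see that the number of possibilities is

$$\ll\sum_{0<\|w\|\ll H}(H/\|w\|)^{2n}\ll H^{2n}.$$

By Propositions 4 and 7(a), this class contributes $\ll p^{m+r}\cdot p^{-r}H^{2n}$.

**Class 3: $P$ is nonspecial and $\sigma(P)=s-1$.** These pairs lie in a set of dimension at most $\Delta$. For $n=3$ this is Proposition 7(d).

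For $n\ge4$, Proposition 7(c) shows that $U$ and $V$ both have quadratic minimal polynomial. A traceless matrix of this kind either has square zero or is diagonalizable with two eigenvalues. Its conjugacy class has dimension $2a(n-a)\le n^2/2$ for some $a$, and the classes depend on at most one parameter. So the pairs lie in a set of dimension at most $n^2+2$.

By the box bound and Proposition 4, this class contributes $\ll p^{m+r}\cdot p^{-(s-1)}H^\Delta$.

**Class 4: $P$ is nonspecial and $\sigma(P)\ge s$.** Here $S\ll p^{m+r-s}$. Apply Lemma 3 to the commuting scheme, with

$$D=2m,\qquad\kappa=(m+r)/2,\qquad k=m+r-2s\ge1.$$

This class contributes $\ll p^{m+r}\cdot p^{-s}H^{m-r+2s}$.

Classes 2, 3 and 4 therefore each contribute $O(p^{m+r})$, by the three inequalities verified below.

| | $2n\theta\le r$ | $\Delta\theta\le s-1$ | $(m-r+2s)\theta\le s$ |
|---|---|---|---|
| $n=3$ | $18/11\le2$ | $3\le3$ | $42/11\le4$ |
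| $n=4$ | $16/9\le3$ | $4\le4$ | $44/9\le5$ |
| $n\ge5$ | $2\le n-1$ | $n+2/n\le2n-4$ | $n+3-6/n\le2n-3$ |

This completes the proof. ∎

## 6. Proof of Theorem 2

Let $Q(T)$ count the independent commuting pairs in $\mathfrak g(\mathbb Z)^2$ of norm at most $T$. The map $A\mapsto nA-(\operatorname{tr}A)I$ sends nontrivial commuting pairs to independent commuting pairs. Each of its fibres contains $O(T)$ matrices of norm at most $T$. The count in Theorem 2 is therefore $O(T^2Q(2nT))$, and it suffices to prove $Q(T)\ll T^{m-\delta_n}$ for large $T$.

Put $H=T^{\theta/(1-\theta)}$, and choose two distinct primes in $[3n^2TH,\,12n^2TH]$. An independent pair, viewed as a $2\times n^2$ matrix, has a nonzero $2\times2$ minor of absolute value at most $2T^2$. This minor cannot be divisible by both primes. So it suffices to bound, for each of the two primes $p$, the number $Q_p$ of pairs that remain independent modulo $p$. Note that $H\le p^\theta$.

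Let $\Omega=\{U\in\mathfrak g(\mathbb Z):\|U\|\le H/2\}$, so that $|\Omega|\gg H^m$. Define a nonnegative function on $\mathfrak g(\mathbb F_p)$ by

$$\Phi(A)=\left|\frac1{|\Omega|}\sum_{U\in\Omega}\psi(\langle A,U\rangle)\right|^2=\sum_{\|U\|\le H}\beta_U\,\psi(\langle A,U\rangle),$$

where $0\le\beta_U\le1/|\Omega|$.

If $A$ is integral with $\|A\|\le T$ and $U\in\Omega$, then $|\langle A,U\rangle|\le p/6$. Each term in the average then has real part at least $1/2$, so $\Phi(A)\ge1/4$. Reduction modulo $p$ is injective on these matrices $A$.

Sum $\Phi(A)\Phi(B)$ over all independent commuting pairs modulo $p$. Proposition 8 gives

$$Q_p\ll H^{-2m}\sum_{\|U\|,\|V\|\le H}|S^*(U,V)|\ll H^{-2m}p^{m+r}\ll T^{\,m-\frac{m\theta-r}{1-\theta}}.$$

The quantity $(m\theta-r)/(1-\theta)$ equals $1/4$ for $n=3$, equals $3/7$ for $n=4$, and equals $1$ for $n\ge5$. ∎

## 7. Proof of Theorem 1

It remains to count the trivial pairs. We may assume that $T$ is an integer, since rounding changes the main term by $O(T^{n^2})$.

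Let $\Lambda=M_n(\mathbb Z)/\mathbb ZI$, a free abelian group of rank $m$. A class $X\in\Lambda$ has well-defined off-diagonal entries and a well-defined *spread*

$$\rho(X)=\max_iX_{ii}-\min_iX_{ii}.$$

If its off-diagonal entries lie in $[-T,T]$, it has exactly $\max(0,\,2T+1-\rho(X))$ representatives of norm at most $T$.

The number of diagonals modulo scalars with spread at most $k$ is $(k+1)^n-k^n$. So the number with spread exactly $k$ is

$$\nu(k)=n(n-1)k^{n-2}+O\big((k+1)^{n-3}\big).$$

Pairs of scalar matrices contribute $O(T^2)$. Every other trivial pair has image $(aX,bX)$ in $\Lambda^2$, where $\gcd(a,b)=1$ and $X\ne0$. This representation is unique up to a simultaneous change of sign.

Fix $(a,b)$, and put

$$h=\max(|a|,|b|),\qquad l=\min(|a|,|b|),\qquad R=2T/h.$$

The number of corresponding pairs is

$$(2\lfloor T/h\rfloor+1)^{n^2-n}\sum_{0\le k\le R}\nu(k)(2T+1-hk)(2T+1-lk)\ -\ (2T+1)^2,$$

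where the last term removes $X=0$. This is zero if $h>2T$. For $h\le2T$, comparison with an integral shows that it equals

$$(2T)^2R^m\,n(n-1)\int_0^1t^{n-2}(1-t)\Big(1-\frac lh\,t\Big)\,dt+O(T^2R^{m-1}).$$

Evaluating the integral gives

$$\frac{(2T)^{m+2}}{h^m}\Big(1-\frac{n-1}{n+1}\cdot\frac lh\Big)+O\Big(\frac{T^{m+1}}{h^{m-1}}\Big).$$

For each $h\ge1$ there are $4\varphi(h)$ coprime pairs $(a,b)$ up to sign, and the mean of $l/h$ over them is $1/2$. For $h\ge2$ the mean follows from the symmetry $l\leftrightarrow h-l$. For $h=1$ the pairs are $(1,0)$, $(0,1)$ and $(1,\pm1)$.

Since $m\ge8$, the error terms sum to $O(T^{m+1})$. Extending the main sum to all $h$ costs $O(T^4)$. The number of trivial pairs is therefore

$$4\Big(1-\frac{n-1}{2(n+1)}\Big)(2T)^{m+2}\sum_{h\ge1}\frac{\varphi(h)}{h^m}+O(T^{m+1}),$$

which equals

$$\frac{2(n+3)}{n+1}\,\frac{\zeta(n^2-2)}{\zeta(n^2-1)}\,(2T)^{n^2+1}+O(T^{n^2}).$$

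Adding the bound of Theorem 2 proves Theorem 1. ∎

## References

[AO] T. C. Anderson and E. M. O'Dorney, *Galois groups of random integer matrices*, arXiv, 2025.

[BSW] T. Browning, W. Sawin and V. Y. Wang, *Pairs of commuting integer matrices*, arXiv, 2024.

[CM] J. Chapman and A. Mudgal, *On commuting integer matrices*, arXiv, 2025.

[FK] É. Fouvry and N. Katz, *A general stratification theorem for exponential sums, and applications*, J. Reine Angew. Math. **540** (2001), 115–166.
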